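\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\1}{{\bf 1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Modular invariance and holomorphic VOAs]{Modular invariant characters and holomorphic vertex operator algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
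By a theorem of Zhu, the character of a rational, $C_2$-cofinite, holomorphic vertex operator algebra is invariant under $\tau\mapsto-1/\tau$. We prove the converse: a self-dual vertex operator algebra of CFT type whose character has this property is rational, $C_2$-cofinite and holomorphic. Neither unitarity nor finite generation is assumed, and only the leading asymptotics of the character is needed. In particular, the classification of holomorphic vertex operator algebras of central charge $24$ with non-zero weight one space holds with all regularity assumptions replaced by modular invariance of the character. The main step is a dimension count which proves the Jacobi identity for the extension of a vertex operator algebra by a self-dual module of quantum dimension one.
\end{abstract}
\maketitle

\section*{Introduction}
An even lattice is unimodular if and only if its theta series is a modular form for the full modular group. Thus unimodularity can be read off from the number of vectors of each norm. For vertex operator algebras (VOAs), one half of this criterion is Zhu's theorem \cite{Zh}: the character of a rational, $C_2$-cofinite, holomorphic VOA is modular invariant. The other half matters because two notions of a holomorphic theory are in use. Schellekens' list \cite{Sc} and Witten's extremal theories \cite{Wi} start from a modular invariant partition function. The mathematical theory, including the classification in central charge $24$ (\cite{EMS,LS19,MS}), starts from rationality, $C_2$-cofiniteness and the uniqueness of the irreducible module.

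For framed VOAs, the first two of these conditions always hold and the third is a counting condition (\cite{DGH}). For example, the extensions used by Lam and Shimakura \cite{LS12} to realize seven cases of Schellekens' list are holomorphic precisely when a totally singular subspace has the largest possible size.

In this article, we show that for all self-dual VOAs of CFT type, the three conditions together are equivalent to a counting condition. Set
$$f_V(q)=\sum_{n\ge0}(\dim V_n)q^n,\qquad \delta(V)=\liminf_{q\to1^-}\frac{f_V(q)}{f_V(q^2)^2}.$$

\begin{theorem}\label{main}
Let $V$ be a self-dual VOA of CFT type, of central charge $c\in\C$, such that $f_V(q)$ converges for $|q|<1$. Then $\delta(V)\ge1$, and the following are equivalent:
\begin{enumerate}[{\rm (1)}]
\item $V$ is rational, $C_2$-cofinite and holomorphic;
\item for some real number $c'$, the function $q^{-c'/24}f_V(q)$, $q=e^{2\pi i\tau}$, is invariant under $\tau\mapsto-1/\tau$;
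\item $\delta(V)=1$.
\end{enumerate}
In this case, $c=c'$.
\end{theorem}

In particular, (1) depends only on the asymptotics of $\dim V_n$. Every simple VOA with one of the partition functions proposed in \cite{Wi} satisfies it. In central charge $24$, we obtain the following.

\begin{corollary}\label{c24}
Let $V$ be a self-dual VOA of CFT type such that
$$\dim V_n\sim \frac{e^{4\pi\sqrt n}}{\sqrt2\,n^{3/4}}\qquad(n\to\infty),$$
as is the case if $q^{-1}f_V(q)-j(\tau)$ is constant. Then $V$ is rational, $C_2$-cofinite and holomorphic of central charge $24$. If $V_1\ne0$, then $V$ is isomorphic to one of the $70$ VOAs with non-zero weight one space in Schellekens' list.
\end{corollary}

When $V_1=0$, the conjecture of \cite{FLM} predicts that $V$ is the moonshine VOA. We do not prove this conjecture.

Let us describe the closest earlier work. Carpi and Codogni \cite{CC} showed that each of the $70$ VOAs above is determined among unitary VOAs by its partition functions in all genera. For conformal nets, the $\mu$-index is related to the twisted sectors of permutation orbifolds in \cite{LX} and, under a modularity assumption, to the asymptotics of characters in \cite{KL}. The principle that modular invariance expresses completeness is developed in \cite{BCKLM}. It is also a familiar idea that the torus partition function is a four-point function of twist fields for $V\otimes V$ (\cite{DFMS,Wi}). These works suggest looking at the twisted module for the transposition of $V\otimes V$, which is what we do. To our knowledge, however, rationality and $C_2$-cofiniteness have not been deduced from the character in general.

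Condition (3) says that the integral part $M$ of this twisted module has quantum dimension one over the fixed point subVOA $U$ of $V\otimes V$. For rational $C_2$-cofinite VOAs with positive conformal weights, such modules are simple currents by \cite{DJX}, where the proof rests on the Verlinde formula. We show without any representation theory that $U\oplus M$ is a VOA (Theorem \ref{ext}). The underlying fact is that a left inverse of a square matrix is also a right inverse. After tensoring with a lattice vertex superalgebra, it allows us to carry commutation relations from $U$ over to $M$. Tensoring with a lattice and comparing dimensions is also the way in which Borcherds \cite{Bo} determined the simple roots of the monster Lie algebra.

The article is arranged in four sections. Section 1 collects the known results that we use. In Section 2, we prove the extension theorem. In Section 3, we apply it to $V\otimes V$ and deduce $C_2$-cofiniteness, the uniqueness of the irreducible module, and rationality. In Section 4, we remove an assumption on the central charge and prove Theorem \ref{main} and Corollary \ref{c24}.

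\section{Preliminary}

\begin{center}
{\bf Notations}\\[2mm]
\begin{small}
\begin{tabular}{ll}
$C_2(V)$& The span of all $a_{(n)}b$ with $a,b\in V$ and $n\le-2$.\\
$f_X(q)$& The graded dimension $\sum_n(\dim X_n)q^n$ of a graded space $X$.\\
$\cF_\lambda$& The Fock module in $V_L$ generated by $e^\lambda$.\\
$p(n)$& The number of partitions of $n$, with $p(n)=0$ for $n<0$.\\
$R_V$& The graded commutative algebra $V/C_2(V)$ with product $a_{(-1)}b$.\\
$V_L$& The vertex superalgebra of a positive definite integral lattice $L$.\\
$X\cdot X'$& The span of all $a_{(n)}b$ with $a\in X$ and $b\in X'$.
\end{tabular}
\end{small}
\end{center}

\subsection{Vertex operator algebras}
We work over $\C$, follow \cite{FHL}, and write $Y(a,z)=\sum a_{(n)}z^{-n-1}$. A VOA $V$ is {\it of CFT type} if $V=\oplus_{n\ge0}V_n$ with $V_0=\C\1$. It is {\it self-dual} if it has a non-degenerate invariant bilinear form. For a VOA of CFT type, this holds if and only if $V$ is simple and $L_1V_1=0$, and the form is then symmetric (\cite{FHL,Li}). We normalize it by $(\1,\1)=1$. We call $V$ {\it rational} if all admissible modules are completely reducible, {\it $C_2$-cofinite} if $\dim R_V<\infty$, and {\it holomorphic} if every irreducible module is isomorphic to $V$. Note that $R_{V\otimes V'}\cong R_V\otimes R_{V'}$.

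The Jacobi identity for a triple $(a,b,v)$ is the family of identities
\begin{equation}\label{Jac}
\begin{split}
&\Res_{z_1}\Res_{z_2}\bigl(Y(a,z_1)Y(b,z_2)v\,F-Y(b,z_2)Y(a,z_1)v\,F\bigr)\\
&\qquad=\Res_{z_2}\Res_{z_1-z_2}Y(Y(a,z_1-z_2)b,z_2)v\,F,
\end{split}
\end{equation}
where $F=(z_1-z_2)^{p_{12}}z_1^{p_{13}}z_2^{p_{23}}$, $p_{ij}\in\Z$, is expanded as usual in each of the three terms. It contains the formulas
\begin{align}
[a_{(m)},b_{(k)}]v&=\sum_{j\ge0}\binom mj(a_{(j)}b)_{(m+k-j)}v,\label{com}\\
(a_{(j)}b)_{(k)}v&=\sum_{l=0}^j(-1)^l\binom jl[a_{(j-l)},b_{(k+l)}]v\qquad(j\ge0).\label{ass}
\end{align}
The usual signs are inserted if $a$ and $b$ are odd elements of a superalgebra.

\begin{lemma}[\cite{Li}]\label{vac}
If a vector $w$ in a $V$-module $X$ satisfies $L_{-1}w=0$, then $a\mapsto a_{(-1)}w$ is a module homomorphism $V\to X$.
\end{lemma}

\begin{proposition}\label{known}
Let $V$ be a simple $C_2$-cofinite VOA of CFT type.
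\begin{enumerate}[{\rm (1)}]
\item {\rm (\cite{Mi04,Hu})} Every finitely generated weak $V$-module has finite length. The modules of finite length form a braided tensor category with twist $e^{2\pi iL_0}$, whose tensor product $\boxtimes$ is universal for logarithmic intertwining operators.
\item {\rm (\cite{Mi15})} The fixed point subVOA of an automorphism of finite order is $C_2$-cofinite.
\item {\rm (\cite{Mc})} If $V\oplus J$ is a simple $\Z_2$-graded VOA with $J\neq0$, then $J\boxtimes J\cong V$.
\end{enumerate}
\end{proposition}

\subsection{Self-dual modules}\label{SFHL}
Let $U$ be a self-dual VOA of CFT type. Let $M\ne0$ be a $U$-module with positive integral weights and a non-degenerate symmetric invariant bilinear form. Give $A=U\oplus M$ the orthogonal sum of the two forms. For $a\in U$ and $w,w'\in M$, define $Y(w,z)a\in M((z))$ and $Y(w,z)w'\in U((z))$ by
\begin{align}
Y(w,z)a&=e^{zL_{-1}}Y(a,-z)w,\label{skew}\\
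(Y(w,z)w',a)&=(w',Y(e^{zL_1}(-z^{-2})^{L_0}w,z^{-1})a).\label{adj}
\end{align}

\begin{proposition}[{\cite[Section 5.6]{FHL}}]\label{FHL}
The form on $A$ is invariant, and $A$ satisfies all the axioms of a VOA, except possibly the Jacobi identity for triples whose three entries all lie in $M$.
\end{proposition}

\subsection{Fock modules}
Let $\cF=\C[a_{-1},a_{-2},\dots]$ with $\deg a_{-n}=n$. Let $a_n=n\,\partial/\partial a_{-n}$ for $n>0$ and let $a_0$ act by $\mu\in\C$. For $b\in\C^\times$, the operators
$$L_n=\frac12\sum_k:a_ka_{n-k}:-\Bigl(\frac b2-\frac1b\Bigr)(n+1)a_n$$
make $\cF$ a Virasoro module, which we denote by $\cF(\mu)$. Let $D_n(\mu)$ be the determinant of the vectors $L_{-n_1}\cdots L_{-n_k}1$, indexed by the partitions of $n$, with respect to the monomial basis.

\begin{proposition}[\cite{TK}, cf.\ {\cite[Chapter 8]{IK}}]\label{det}
Up to a non-zero factor depending only on $n$,
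$$D_n(\mu)=\prod_{r,s\ge1}\Bigl(\mu+\frac{(r-1)b}{2}-\frac{s-1}{b}\Bigr)^{p(n-rs)}.$$
\end{proposition}

\subsection{Twisted modules for the transposition}
Let $V$ be a VOA of central charge $c$, and let $\pi$ be the automorphism of $V\otimes V$ which exchanges the factors.

\begin{proposition}[\cite{BDM}]\label{BDM}
Every $V$-module $X$ carries a $\pi$-twisted $V\otimes V$-module structure $T(X)$ with
$$Y_\pi(a\otimes\1,z)=Y_X(\Delta(z)a,z^{1/2}),\qquad \Delta(z)=\exp\Bigl(\sum_{j>0}c_jz^{-j/2}L_j\Bigr)(2z^{1/2})^{-L_0},$$
where the $c_j$ are universal constants. Replacing $z^{1/2}$ by $-z^{1/2}$ gives $Y_\pi(\1\otimes a,z)$. The functor $T$ is an isomorphism between the categories of $V$-modules and of $\pi$-twisted $V\otimes V$-modules. Moreover,
\begin{equation}\label{twvir}
Y_\pi(\omega\otimes\1,z)=\frac14\sum_{n\in\Z}L_nz^{-n/2-2}+\frac{c}{32}z^{-2}.
\end{equation}
\end{proposition}

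Propositions \ref{FHL} and \ref{BDM} require neither rationality nor $C_2$-cofiniteness.

\section{Extensions by modules of quantum dimension one}
In this section, we prove the following theorem.

\begin{theorem}\label{ext}
Let $U$ and $M$ be as in Section \ref{SFHL}, and assume that $f_U(q)$ and $f_M(q)$ converge for $|q|<1$. Then
$$\liminf_{q\to1^-}f_M(q)/f_U(q)\ge1.$$
If equality holds, then $A=U\oplus M$ is a simple VOA.
\end{theorem}

\subsection{Injectivity of lattice vertex operators}
Define operators $\Gamma_d$ of degree $d$ on $\cF$ by
$$\Gamma(z)=\sum_{d\in\Z}\Gamma_dz^d=\exp\Bigl(b\sum_{n>0}\frac{a_{-n}}nz^n\Bigr)\exp\Bigl(-b\sum_{n>0}\frac{a_n}nz^{-n}\Bigr).$$

\begin{lemma}\label{inj}
If $b^2$ is a positive even integer, then $\Gamma_d$ is injective for all $d\ge0$.
\end{lemma}
\begin{proof}
First let $b\ne0$ be arbitrary, and set $\theta=b^2/2$. The field $z^{-1}\Gamma(z)$ from $\cF(-1/b)$ to $\cF(b-1/b)$ is primary of weight $1$. Hence its residue $\Gamma_0$ commutes with the Virasoro algebra. Since $\Gamma_01=1$, Proposition \ref{det} gives, for generic $b$,
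$$\det(\Gamma_0|\cF_n)=\frac{D_n(b-1/b)}{D_n(-1/b)}=\prod_{r,s\ge1}\left(\frac{(r+1)\theta-s}{(r-1)\theta-s}\right)^{p(n-rs)}.$$
At a positive integer $\theta$, the numerator and the denominator both vanish to order $\sum_{r\ge1}p(n-r(r+1)\theta)$. The left side is a polynomial in $b$, so it is non-zero there. This proves the case $d=0$.

Let $d>0$ and $t\in\C$. Choose $t_n\in\C$ with $\exp(b\sum t_nz^n/n)=1+tz^d$. The algebra automorphism $a_{-n}\mapsto a_{-n}+t_n$ of $\cF$ preserves each finite-dimensional space $\cF_{\le N}$, and it conjugates $\Gamma_d$ to $\Gamma_d+t\Gamma_0$. The latter is injective on $\cF_{\le N}$ for large $t$. Hence so is $\Gamma_d$.
\end{proof}

\subsection{An auxiliary lattice}
Fix homogeneous $v_1,v_2,v_3\in M$ and integers $p_{12},p_{13},p_{23}$. Our aim is to prove \eqref{Jac} for these data.

Let $h$ be the lowest weight of $M$. The form on $M_h$ is symmetric and non-degenerate, so by \eqref{adj} there is $u\in M_h$ with $Y(u,z)u=z^{-2h}(\1+O(z))$. Let $L$ be a lattice with basis $\alpha,\beta_1,\beta_2,\beta_3$ such that
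$$(\alpha,\alpha)=2h-1,\qquad(\alpha,\beta_i)=K,\qquad(\beta_i,\beta_j)=p_{ij}\quad(i<j).$$
Here $K$ is a positive integer, specified in Lemma \ref{far}, and the $(\beta_i,\beta_i)$ are even integers so large that $L$ is positive definite. Set
$$\cU=U\otimes V_L,\qquad\cM=M\otimes V_L,\qquad\cA=\cU\oplus\cM,$$
and write $\cU^\lambda=U\otimes\cF_\lambda$, $\cM^\lambda=M\otimes\cF_\lambda$, $\cA^\lambda=A\otimes\cF_\lambda$ for $\lambda\in L$. We give $\cA$ the tensor product vertex operators and the parity of $V_L$.

The Jacobi identity for a given triple says that three series are expansions of one rational function. This property passes to tensor products. Hence, by Proposition \ref{FHL}, {\it the Jacobi identity holds in $\cA$ for all triples with at least one entry in $\cU$.}

Consider the odd element $\psi=u\otimes e^\alpha$ and the even elements $y_i=v_i\otimes e^{\beta_i}$ of $\cM$.

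\begin{lemma}\label{far}
If $K$ is large enough, then $\psi_{(m)}y_i=0$ and $\psi_{(m)}(y_{i(l)}y_j)=0$ for all $m,l\ge0$ and $i\ne j$.
\end{lemma}
\begin{proof}
The vectors $y_i$ and $y_{i(l)}y_j$ are sums of terms $a\otimes Pe^\gamma$, where $(\alpha,\gamma)\ge K$ and $P$ is a monomial in the creation operators. The weights of $a$ and $P$ are bounded in terms of the $v_i$ and $p_{ij}$ only. Since $A$ has no negative weights, $Y(\psi,z)(a\otimes Pe^\gamma)=O(z^{K-h-\wt a-\wt P})$.
\end{proof}

We fix such a $K$. For an integer $n$, set
$$x=\psi_{(n)},\qquad\rho=\tfrac12(\psi_{(0)}\psi)_{(2n)}.$$

\begin{lemma}\label{sq}
\begin{enumerate}[{\rm (1)}]
\item The operator $\rho$ commutes on $\cA$ with $x$ and with all modes of the $y_i$.
\item We have $x^2=\rho$ on $\cU$.
\item For each $\lambda\in L$, the map $x:\cU^\lambda\to\cM^{\lambda+\alpha}$ is injective for all sufficiently negative $n$.
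\end{enumerate}
\end{lemma}
\begin{proof}
We have $Y(\psi,z)\psi=\pm z^{-1}(\1\otimes e^{2\alpha}+O(z))$. Hence (2) follows from \eqref{com}, and $\rho=\pm\frac12\,{\rm id}_A\otimes e^{2\alpha}_{(2n)}$. This gives (1), because $e^{2\alpha}$ is even and $(2\alpha,\alpha),(2\alpha,\beta_i)\ge0$.

Write $\cF_\lambda$ as the tensor product of the Fock spaces of $\C\alpha$ and of $\alpha^\perp$. Up to sign, $e^{2\alpha}_{(2n)}:\cF_\lambda\to\cF_{\lambda+2\alpha}$ is $\Gamma_d\otimes{\rm id}$ with $b^2=4(2h-1)$ and $d=-2n-1-2(\alpha,\lambda)$. Thus (3) follows from (2) and Lemma \ref{inj}.
\end{proof}

Since $x$ shifts weights by a constant, (3) gives $f_M(q)\ge q^ef_U(q)$ for $0<q<1$ and some constant $e$. This proves the inequality in Theorem \ref{ext}.

\subsection{Commutation relations up to small rank}
Assume now that equality holds. Fix a sequence $q_k\to1^-$ with $f_M(q_k)/f_U(q_k)\to1$.

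\begin{definition}
A weight-graded subspace $S$ of some $\cA^\lambda$ is {\it small} if $f_S(q_k)/f_{\cU^0}(q_k)\to0$.

Let $X$ be an operator on $\cA$, possibly depending on $n$, which is homogeneous for the weight and for the $L$-grading, with $L$-degree independent of $n$. We write {\it $X\approx0$ on $\cU$} if, for each $\lambda\in L$, the space $X\cU^\lambda$ is small for all sufficiently negative $n$. We use the same notation for $\cM$ and $\cA$, and write $X\approx X'$ for $X-X'\approx0$.
\end{definition}

A finite sum of small subspaces is small. Since $q_k\to1$, the image of a small subspace under a homogeneous operator is small. Hence the operators with $X\approx0$ on $\cA$ are stable under sums in a given degree, and under composition on either side with operators as in the definition. The space $\cU^0$ is not small.

\begin{lemma}\label{cancel}
If $Xx\approx0$ on $\cU$, then $X\approx0$ on $\cM$.
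\end{lemma}
\begin{proof}
Let $\lambda\in L$ and let $n$ be sufficiently negative. By Lemma \ref{sq} (3) and the choice of $q_k$, the graded dimensions of $x\cU^{\lambda-\alpha}$ and of $\cM^\lambda$ are both asymptotic to $f_{\cU^0}(q_k)$. Hence $\cM^\lambda=x\cU^{\lambda-\alpha}\oplus S$ with $S$ small. The images of both summands under $X$ are small.
\end{proof}

\begin{lemma}\label{approx}
For $i\ne j$ and $k\in\Z$, we have $[y_{i(0)},y_{j(k)}]\approx(y_{i(0)}y_j)_{(k)}$ on $\cA$.
\end{lemma}
\begin{proof}
We apply Lemma \ref{cancel} three times. By Lemma \ref{sq},
$$(x^2-\rho)x=x(x^2-\rho)=0\quad\text{on }\cU.$$
Hence $x^2\approx\rho$ on $\cA$.

Next, let $y$ be any mode of one of the $y_i$. By Lemma \ref{far} and \eqref{com}, $[x,y]=0$ on $\cU$. Therefore
$$[x,y]x=xyx-yx^2=x^2y-y\rho=(x^2-\rho)y\approx0\quad\text{on }\cU.$$
Hence $[x,y]\approx0$ on $\cA$.

Finally, let $E=[y_{i(0)},y_{j(k)}]-(y_{i(0)}y_j)_{(k)}$, which vanishes on $\cU$ by \eqref{com}. Since $y_{i(0)}y_j\in\cU$, its modes commute with $x$ on all of $\cA$ by Lemma \ref{far} and \eqref{com}. Together with the previous paragraph, this gives $[x,E]\approx0$ on $\cA$. Thus $Ex\approx xE=0$ on $\cU$, and so $E\approx0$ on $\cM$.
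\end{proof}

\subsection{Proof of Theorem \ref{ext}}
We now pass to an exact identity.

\begin{lemma}\label{xi}
The vector
$$\xi=y_{1(0)}y_{2(0)}y_3-y_{2(0)}y_{1(0)}y_3-(y_{1(0)}y_2)_{(0)}y_3$$
is zero.
\end{lemma}
\begin{proof}
For even $a$ and $b$, the formula $[a_{(0)},b_{(k)}]=(a_{(0)}b)_{(k)}$ holds on $\cA$ if $a$ or $b$ lies in $\cU$. Hence, by Lemma \ref{approx}, for all $k\in\Z$,
$$\xi_{(k)}\approx[y_{1(0)},[y_{2(0)},y_{3(k)}]]-[y_{2(0)},[y_{1(0)},y_{3(k)}]]-[[y_{1(0)},y_{2(0)}],y_{3(k)}]=0.$$

Suppose that $\xi\ne0$. It is a homogeneous vector of $M\otimes V_B$, where $B$ is the even lattice spanned by the $\beta_i$. The space $A\otimes V_B$ has a non-degenerate invariant form, so $(w_{(-1)}\1,\xi)\ne0$ for some $w\in M\otimes V_B$. By invariance, there are a homogeneous $w'\in M\otimes V_B$ and an integer $j$ with $w'_{(j)}\xi=\1$. Here $j=\wt\,w'+\wt\,\xi-1\ge0$. By \eqref{ass},
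$${\rm id}=(w'_{(j)}\xi)_{(-1)}=\sum_{l=0}^j(-1)^l\binom jl[w'_{(j-l)},\xi_{(l-1)}]\approx0\quad\text{on }\cU.$$
This says that $\cU^0$ is small, a contradiction.
\end{proof}

The coefficient of $e^{\beta_1+\beta_2+\beta_3}$ in $Y(e^{\beta_1},z_1)Y(e^{\beta_2},z_2)e^{\beta_3}$ is the expansion of
$$\pm(z_1-z_2)^{p_{12}}z_1^{p_{13}}z_2^{p_{23}}.$$
Since $V_B$ is a VOA, the opposite product and the iterate give the other two expansions of the same function. Therefore the vanishing of the component of $\xi$ in $M\otimes e^{\beta_1+\beta_2+\beta_3}$ is exactly \eqref{Jac} for $(v_1,v_2,v_3)$ and the exponents $p_{ij}$. These data were arbitrary, so $A$ is a VOA by Proposition \ref{FHL}. It is self-dual and of CFT type, and hence simple. \qed

\section{The permutation orbifold of $V\otimes V$}
Let $V$ be a self-dual VOA of CFT type such that $f_V(q)$ converges for $|q|<1$. In Sections 3.1--3.3, we assume the following:
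\begin{equation}\label{hyp}
\text{$c=16h$ with $h\in\Z_{>0}$, and $V_{E_8}$ is a tensor factor of $V$.}
\end{equation}
Let $U$ and $U^-$ be the eigenspaces of $\pi$ in $V\otimes V$ for $1$ and $-1$. Then $U$ is a self-dual VOA of CFT type.

\subsection{Construction of the extension}
We identify $T(V)$ with $V$ as a vector space. We keep the notation $L_n$ for the Virasoro operators of $V$, and write $L_n^\pi$ for those of $T(V)$. By \eqref{twvir},
$$L_0^\pi=\tfrac12L_0+h,\qquad L^\pi_{\pm1}=\tfrac12L_{\pm2}.$$
Thus $T(V)=M\oplus M^-$, where $M=\oplus_nV_{2n}$ and $M^-=\oplus_nV_{2n+1}$ are $U$-modules with weights in $\Z_{>0}$ and in $1/2+\Z$, respectively. The modes of $U^-$ exchange them. Since $T(V)$ is irreducible, $T(V)=U\cdot w+U^-\cdot w$ for all $w\ne0$. Hence $M$ is irreducible and $U^-\cdot M=M^-\ne0$. We write $\sigma$ for $\1\in V$ viewed as a vector of $M$. It spans the lowest weight space, of weight $h$.

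\begin{lemma}\label{form}
The $U$-module $M$ has a non-degenerate symmetric invariant bilinear form.
\end{lemma}
\begin{proof}
The contragredient of $T(V)$ is a $\pi$-twisted module, so it equals $T(X)$ for a $V$-module $X$. By \eqref{twvir}, the operator $L_n$ of $X$ is the transpose of the operator $L_{-n}$ of $V$. Hence $f_X=f_V$, and $L_{-1}X_0=0$ because $L_1V_1=0$. By Lemma \ref{vac} and the simplicity of $V$, we have $X\cong V$. Thus $T(V)$ has a non-degenerate invariant form, and so does $M$. The difference between this form on $M$ and its transpose is an invariant form whose radical contains $\sigma$. It vanishes because $M$ is irreducible.
\end{proof}

\begin{proposition}\label{A}
We have $\delta(V)\ge1$. If $\delta(V)=1$, then $A=U\oplus M$ is a simple VOA.
\end{proposition}
\begin{proof}
We have
$$f_U(q^2)=\tfrac12\bigl(f_V(q^2)^2+f_V(q^4)\bigr),\qquad f_M(q^2)=\tfrac12q^{2h}\bigl(f_V(q)+f_V(-q)\bigr).$$
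Let $q\to1^-$. Since $V_{E_8}$ is a tensor factor of $V$,
$$\frac{f_V(q^4)}{f_V(q^2)^2}\le\frac1{f_V(q^2)}\to0,\qquad\frac{|f_V(-q)|}{f_V(q)}\le\prod_{n\ \rm odd}\Bigl(\frac{1-q^n}{1+q^n}\Bigr)^8\to0.$$
Hence $\liminf f_M/f_U=\delta(V)$, and we apply Theorem \ref{ext}.
\end{proof}

\subsection{$C_2$-cofiniteness}

\begin{lemma}\label{C2}
Let $a\in U_n$, $w\in V_k$ and $N>n+k$. Then the components of $Y_\pi(a,z)w$ in $V_N$ belong to $C_2(V)$.
\end{lemma}
\begin{proof}
We prove this for every vector $a=a'\otimes a''=(a'\otimes\1)_{(-1)}(\1\otimes a'')$ of weight $n$ in $V\otimes V$. The operator $\Delta(z)$ does not raise weights. Hence, by weak associativity for twisted modules, each coefficient of $Y_\pi(a,z)w$ is a linear combination of vectors $b_{(i)}b'_{(j)}w$, computed in $V$, with $b,b'$ homogeneous and $\wt\,b+\wt\,b'\le n$. If such a vector has weight $N>n+k$, then $i+j\le-3$. If $i\le-2$, it lies in $C_2(V)$. Otherwise $j\le-2$, and
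$$b_{(i)}b'_{(j)}w=b'_{(j)}b_{(i)}w+\sum_{l\ge0}\binom il(b_{(l)}b')_{(i+j-l)}w\in C_2(V).\qedhere$$
\end{proof}

\begin{proposition}\label{cofin}
If $\delta(V)=1$, then $V$ is $C_2$-cofinite.
\end{proposition}
\begin{proof}
In this proof, $Y$, the products $w_{(j)}v$ and the form $(\ ,\ )$ are those of the VOA $A$. Let $N$ be even and let $v\in V_N\subset M$ be orthogonal to $C_2(V)\cap V_N$. By Lemma \ref{C2},
\begin{equation}\label{orth}
(v,Y(a,z)w)=0\qquad(a\in U_n,\ w\in V_k,\ k\text{ even},\ n+k<N).
\end{equation}

First, we show that $\omega$ is nilpotent in $R_V$. Since $A$ has no negative weights, $(v,Y(\sigma,z_1)Y(\sigma,z_2)\sigma)$ is the expansion of
$$\frac{P(z_1,z_2)}{(z_1z_2(z_1-z_2))^{2h}},$$
where $P$ is a homogeneous polynomial of degree $N/2+4h$. Another expansion of this function is $(v,Y(Y(\sigma,z_0)\sigma,z_2)\sigma)$ with $z_0=z_1-z_2$, and this is $O(z_0^{N-2h})$ by \eqref{orth}. Hence $(z_1-z_2)^N$ divides $P$, and $P=0$ if $N>8h$. The coefficient of $z_2^{-2h}$ in $Y(\sigma,z_2)\sigma$ is a non-zero multiple of $\1$. So we obtain $(v,e^{z_1L^\pi_{-1}}\sigma)=0$, that is, $v$ is orthogonal to $L_{-2}^{N/2}\1\in V_N$. This holds for all $v$ as above. Therefore $\omega^{N/2}=0$ in $R_V$ for even $N>8h$.

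Next, we show that $R_V/\omega R_V$ vanishes in large even weights. The space $M\cdot M$ is a non-zero ideal of $U$, so it contains the conformal vector of $A$. Choose an even $k$ such that this vector lies in $M'\cdot M'$, where $M'=M\cap V_{\le k}$. Let $N\ge3k+4h$, and assume in addition that $v$ is orthogonal to $L_{-2}V_{N-2}=L^\pi_{-1}V_{N-2}$. By \eqref{skew} and \eqref{orth},
$$(v,Y(w,z)a)=(v,Y(a,-z)w)=0\qquad(w\in M',\ a\in U_n,\ n<N-k).$$
Since $M'$ is stable under $L_1^\pi$, it follows from \eqref{adj} that $Y(w,z)v$ has no component of weight less than $N-k$. For homogeneous $w\in M'$ and $j\ge0$, the weight of $w_{(j)}v$ is at most $(N+k)/2+2h-1<N-k$. Hence $w_{(j)}v=0$. Thus $Y(v,z)$ commutes with the vertex operators of $M'$, and therefore with those of $M'\cdot M'$. This gives $L_0^\pi v=0$, and so $v=0$.

The two steps show that the even weight part of $R_V$ is finite-dimensional. Write $V=V'\otimes V_{E_8}$, so that $R_V=R_{V'}\otimes R_{V_{E_8}}$. The second factor is finite-dimensional and non-zero in weights $0$ and $1$. Hence the even and odd weight parts of $R_{V'}$ are both finite-dimensional, and so is $R_V$.
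\end{proof}

\subsection{Irreducible modules}

\begin{proposition}\label{holo}
If $\delta(V)=1$, then $V$ is holomorphic.
\end{proposition}
\begin{proof}
By Propositions \ref{cofin} and \ref{known}, the VOA $U$ is $C_2$-cofinite and its modules of finite length form a braided tensor category. Applying Proposition \ref{known} (3) to $A$ and to $V\otimes V$, we see that $M$ and $U^-$ are invertible objects.

For an irreducible $U$-module $Z$, the module $M\boxtimes Z$ is irreducible, so the double braiding acts on it by a scalar $m(Z)\ne0$. By the hexagon axioms, $m(U^-\boxtimes Z)=m(U^-)m(Z)$. The twisted module structure gives a non-zero homomorphism $U^-\boxtimes M\to M^-$. The twist is $1$ on $U^-$ and on $M$, and it is $-1$ on $M^-$. Hence $m(U^-)=-1$, and
\begin{equation}\label{nofix}
U^-\boxtimes Z\not\cong Z\quad\text{for every irreducible $U$-module $Z$.}
\end{equation}

Let $X$ be an irreducible $V$-module, and let $Z$ be an irreducible $U$-submodule of the irreducible $V\otimes V$-module $X\otimes V$. Then $X\otimes V=Z+U^-\cdot Z$. The second summand is a quotient of the irreducible module $U^-\boxtimes Z$, so the sum is direct by \eqref{nofix}. The modes of $U^-$ exchange the summands. The map which is $1$ on $Z$ and $-1$ on $U^-\cdot Z$ is therefore an isomorphism from $X\otimes V$ to its conjugate by $\pi$, which is isomorphic to $V\otimes X$. Restricting to $V\otimes\1$, we obtain $X\cong V$.
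\end{proof}

\subsection{Rationality}
The next proposition does not use \eqref{hyp}.

\begin{proposition}\label{rat}
A self-dual, $C_2$-cofinite, holomorphic VOA $V$ of CFT type is rational.
\end{proposition}
\begin{proof}
By Proposition \ref{known} (1), it suffices to show that every exact sequence $0\to V\to X\to V\to0$ of weak modules splits. Let $w\in X$ be a lift of $\1$ of generalized weight $0$. Then $J=L_{-1}w$ lies in the weight one space of the submodule $V$. For $a\in V$, we have $a_{(0)}w\in V$, and hence $a_{(0)}J=L_{-1}a_{(0)}w\in L_{-1}V$. By skew-symmetry, $J_{(0)}a\in L_{-1}V$. Consider
$$J_{(1)}(a_{(n)}b)=(J_{(1)}a)_{(n)}b+a_{(n)}J_{(1)}b+(J_{(0)}a)_{(n+1)}b.$$
The last term lies in $C_2(V)$ for $n\le-2$ and vanishes for $n=-1$. Hence $J_{(1)}$ induces a derivation $D$ of $R_V$.

If $J\ne0$, then by self-duality there is $a\in V_1$ with $Da=1$. Since $R_V$ is finite-dimensional, $a^m=0$ for some $m$. Then $m!=D^m(a^m)=0$ in $R_V$, a contradiction. Hence $J=0$, and the sequence splits by Lemma \ref{vac}.
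\end{proof}

\section{Characterization of holomorphic VOAs}

\subsection{Reduction to central charge divisible by $16$}
If condition (2) of Theorem \ref{main} holds, then
\begin{equation}\label{cardy}
f_V(e^{-2\pi t})=e^{\frac{\pi c'}{12}(1/t-t)}f_V(e^{-2\pi/t})\sim e^{\pi c'/(12t)}\qquad(t\to0^+),
\end{equation}
and hence $f_V(q)/f_V(q^2)^2\to1$ as $q\to1^-$. This applies to $V_{E_8}$, whose character is $j^{1/3}$.

\begin{lemma}\label{red}
Let $V$ be as in Theorem \ref{main}. There is a self-dual VOA $V'$ of CFT type, with $f_{V'}$ convergent for $|q|<1$, such that $V\otimes V'$ satisfies \eqref{hyp} and $\delta(V\otimes V')=\delta(V)^k$ for some $k\ge1$.
\end{lemma}
\begin{proof}
Let $\gamma$ be a field automorphism of $\C$. Extension of scalars along $\gamma$ gives a self-dual VOA $V^\gamma$ of CFT type with central charge $\gamma(c)$ and graded dimension $f_V$. If $c$ is algebraic, then the sum of its conjugates is rational. If $c$ is transcendental, then $\gamma(c)=-c$ for some $\gamma$. In both cases, allowing repetitions, we find $\gamma_1={\rm id},\gamma_2,\dots,\gamma_k$ with $\sum\gamma_i(c)\in16\Z$. Set
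$$V'=V^{\gamma_2}\otimes\dots\otimes V^{\gamma_k}\otimes V_{E_8}^{\otimes2l}$$
with $l$ large. Then \eqref{hyp} holds for $V\otimes V'$, and $f_{V\otimes V'}=f_V^kf_{V_{E_8}}^{2l}$. The claim follows from \eqref{cardy} for $V_{E_8}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $V'$ be as in Lemma \ref{red}. By Proposition \ref{A}, $\delta(V)^k\ge1$, and so $\delta(V)\ge1$.

Assume (1). By \cite{Zh}, the transformation $\tau\mapsto-1/\tau$ multiplies $q^{-c/24}f_V(q)$ by a constant, and $c\in8\Z$. Evaluating at $\tau=i$ shows that the constant is $1$. Thus (2) holds with $c'=c$. By \eqref{cardy}, (2) implies (3), and $c'$ is determined by $f_V$.

Assume (3). Then $\delta(V\otimes V')=1$, so $V\otimes V'$ is $C_2$-cofinite and holomorphic by Propositions \ref{cofin} and \ref{holo}. Since $R_{V\otimes V'}=R_V\otimes R_{V'}$, the VOA $V$ is $C_2$-cofinite. If $X$ is an irreducible $V$-module, then $X\otimes V'$ is an irreducible $V\otimes V'$-module. It is therefore isomorphic to $V\otimes V'$, and restriction to $V$ gives $X\cong V$. Hence $V$ is holomorphic, and it is rational by Proposition \ref{rat}. \qed

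\subsection{Proof of Corollary \ref{c24}}
By the formula of Petersson and Rademacher, the coefficients of $j$ have the asymptotics assumed for $\dim V_n$. Hence $f_V(q)$ converges for $|q|<1$, and $f_V(e^{-2\pi t})\sim j(it)\sim e^{2\pi/t}$ as $t\to0^+$. Thus $\delta(V)=1$. By Theorem \ref{main}, $V$ is rational, $C_2$-cofinite and holomorphic, and $c=24$ by \eqref{cardy}. Up to isomorphism, there are exactly $70$ such VOAs of CFT type with $V_1\ne0$, one for each non-zero Lie algebra in Schellekens' list (\cite{EMS,LS19,MS}). \qed

\begin{remark}
Self-duality cannot be omitted in Theorem \ref{main}. Write $V_{E_8}=V_{D_8}\oplus S$ and replace all products of two elements of $S$ by zero. The result is a VOA of CFT type with character $j^{1/3}$ which is not rational.

Nor does $\delta(V)<\infty$ imply $C_2$-cofiniteness. The simple affine VOA of $\mathfrak{sl}_2$ at level $-1/2$ is not $C_2$-cofinite. It is the even part of a $\beta\gamma$-system, so its graded dimension is $\frac12\sum_\pm\prod_{n\ge1}(1\pm q^{n-1/2})^{-2}$, which gives $\delta=4$.
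\end{remark}

\end{document}
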